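\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbb{G}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HZ}{H\underline{\mathbb{Z}}}
\newcommand{\sm}{\mathbin{\overline{\wedge}}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\pr}[1]{[\![#1]\!]}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
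\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ten}{Ten}
\DeclareMathOperator*{\colim}{colim}

\title{Finite resolutions of the $K(n)$-local sphere at all heights and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goerss, Henn, Mahowald and Rezk resolved the $K(2)$-local sphere at the prime $3$ by fixed point spectra $E^{hF}$ for finite subgroups $F$ of the Morava stabilizer group, and Henn raised the problem of realizing such resolutions in general. We show that at every height and prime the $K(n)$-local sphere has a resolution of length $n^2$ whose terms are finite wedges of spectra $E^{hF}$, with $F$ a finite $p$-group. In fact, every finite permutation resolution that splits over the finite subgroups can be realized. We deduce that the product of the $E^{hF}$ is descendable of index exactly $n^2+1$, so that the length cannot be improved. The proof is by descent, and needs no information about the homotopy groups of the $E^{hF}$.
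\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{GHMR} Goerss, Henn, Mahowald and Rezk showed that the $K(2)$-local sphere at the prime $3$ can be assembled from finitely many spectra that are much better understood. To describe their result, let $E=E_n$ be the Lubin--Tate spectrum of height $n\ge1$, with
\[
E_*\cong W(\mathbb{F}_{p^n})\pr{u_1,\ldots,u_{n-1}}[u^{\pm1}],
\]
and let $\bG=\bG_n$ be the extended Morava stabilizer group, a compact $p$-adic analytic group of dimension $n^2$. Devinatz and Hopkins \cite{DH} construct spectra $E^{hG}$ for the closed subgroups $G\subseteq\bG$, with $E^{h\bG}\simeq L_{K(n)}S^0$. The building blocks of \cite{GHMR} are the spectra $E^{hF}$ with $F$ finite, and the model is the fiber sequence $L_{K(1)}S^0\to KO_2\to KO_2$ at the prime $2$. We write $E^\vee_*X=\pi_*L_{K(n)}(E\wedge X)$ for the Morava module of $X$.

\begin{defn}\label{def:resolution}
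A \emph{resolution of length $d$} of a $K(n)$-local spectrum $Z$ is a sequence $Z\to Y_0\to\cdots\to Y_d$ obtained by splicing cofiber sequences of $K(n)$-local spectra
\[
Z_s\to Y_s\to Z_{s+1}\qquad(0\le s\le d),\qquad Z_0=Z,\quad Z_{d+1}=0,
\]
such that $0\to E^\vee_*Z\to E^\vee_*Y_0\to\cdots\to E^\vee_*Y_d\to0$ is exact.
\end{defn}

In particular, $Z$ sits at the top of a finite tower of fibrations with fibers $\Sigma^{-s}Y_s$. The problem is to find a resolution of $L_{K(n)}S^0$, for all $n$ and $p$, by summands of finite wedges of spectra $E^{hF}$ with $F$ finite. See \cite{BB} for a survey of such resolutions and their uses.

The algebraic half of the problem is understood. Henn \cite{Henn} resolved the trivial $\bG$-module $\Zp$ by summands of permutation modules $\Zp\pr{\bG/F}$ for all odd $p$, and Symonds \cite{Symonds} developed such resolutions for general profinite groups. Henn then posed the problem of realizing his resolutions by spectra. He solved it when $\bG$ has no $p$-torsion, and when $n=p-1$. For $n=p=2$, resolutions were constructed by Bobkova and Goerss \cite{BG} and by Henn \cite{Henn2}. Beyond height $2$, we know of no construction when $p=2$, or when $n=k(p-1)$ with $k\ge2$. The difficulty is that the obstructions are Toda brackets of maps between the $E^{hF}$. In the known cases with $p$-torsion these are controlled by computing $\pi_*E^{hF}$, and such computations are not available in general.

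\subsection{Contents of the paper}
Our main result solves the problem at all heights and primes. It turns out that neither summands nor suspensions are needed (Corollary~\ref{cor:main}).

\begin{thm}\label{thm:A}
For every prime $p$ and every $n\ge1$ there is a resolution
\[
L_{K(n)}S^0\to Y_0\to Y_1\to\cdots\to Y_{n^2}
\]
in which each $Y_s$ is a finite wedge of spectra $E^{hF}$, for finite $p$-subgroups $F\subseteq\bG$. For any closed subgroup $G\subseteq \bG$, the spectrum $E^{hG}$ has a resolution of length $\dim G$ by retracts of finite wedges of spectra $E^{hF}$, for finite $p$-subgroups $F\subseteq G$.
\end{thm}

We begin in Section~\ref{sec:algebra} with the algebra. An \emph{$\cF$-resolution} is a resolution by summands of finite sums of modules $\Zp\pr{\bG/F}$ which stays exact on passing to the fixed points of any finite $p$-subgroup. We show that $\Zp\pr{\bG/G}$ has one of length $\dim G$. Theorem~\ref{thm:A} is then a consequence of the following answer to Henn's realization problem (Theorem~\ref{thm:realization}).

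\begin{thm}\label{thm:B}
Every $\cF$-resolution $P_\bullet\to\Zp\pr{\bG/G}$ of finite length is realized by a resolution of $E^{hG}$. Its terms $Y_s$ are retracts of finite wedges of spectra $E^{hF}$ with $F$ finite, and $E^\vee_*Y_\bullet\cong\Hom^c(P_\bullet,E_*)$ as complexes of Morava modules.
\end{thm}

The proof resembles the pattern of descent that Heard uses in \cite{Heard} to study dualizable and invertible objects: one settles a question after a conservative base change, where it becomes algebra, and then descends the answer. We use two base changes. In Section~\ref{sec:spectra} we build the resolution in a category of profinite genuine $\bG$-spectra, by lifting it along the map from the sphere to the Eilenberg--Mac\,Lane spectrum $\HZ$. There are no obstructions to doing so, because the relevant mapping spectra are connective. In Section~\ref{sec:descent} we transport the result to the $K(n)$-local category, and check that the tower converges after base change to the descendable algebra $E$.

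Descendability of $E$ means that some smash power of the fiber of $L_{K(n)}S^0\to E$ maps trivially to the sphere. It gives nilpotence theorems and horizontal vanishing lines \cite[\S\S4--5]{Heard}, but without explicit exponents. In Section~\ref{sec:index} we show that if $E$ is replaced by the spectra $E^{hF}$, then the exponent can be determined exactly, and does not depend on $p$ (Theorem~\ref{thm:index}).

\begin{thm}\label{thm:C}
Let $R=\prod E^{hF}$, where $F$ runs over the conjugacy classes of finite $p$-subgroups of $\bG$, and let $I$ be the fiber of $L_{K(n)}S^0\to R$. The $K(n)$-local smash power $I^{\sm m}\to L_{K(n)}S^0$ is null if and only if $m\ge n^2+1$. In particular, the length $n^2$ in Theorem~\ref{thm:A} is the least possible.
\end{thm}

These are existence results, and we do not determine the number of wedge summands in $Y_s$. We also make no claim about algebraic resolutions which fail to split over finite subgroups, such as the duality resolutions of \cite{GHMR,BG}.

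\subsection*{Sources of the method}
The existence of permutation resolutions of finite type and finite length is due to Henn and Symonds. We give a proof because we need a precise form of it, including the length. The proof uses Serre's induction argument \cite{Serre71}, and Brauer quotients as in the work of Brou\'e and Bouc \cite{Broue,Bouc}. For discrete groups, the analogous bound on the length is due to Mart\'inez-P\'erez and Nucinkis \cite{MPN}, and B\'arcenas, Degrijse and Patchkoria \cite{BDP} use resolutions of Mackey functors to build stable classifying spaces for proper actions. Section~\ref{sec:spectra} is a profinite relative of their idea. The lower bound in Theorem~\ref{thm:C} adapts Strickland's computation of the dual of $E$ \cite{Strickland}.

\subsection*{Conventions and notation}
Modules over a profinite group are pro-$p$ abelian groups with a continuous action, and maps between them are continuous. We write $N^H$ and $N_H$ for invariants and coinvariants, $\Lambda=\Zp\pr{\bG}$, and $\cF$ for the set of finite $p$-subgroups of $\bG$. Continuous homomorphisms and functions into $E_*$ are denoted $\Hom^c$ and $\Map^c$. Mapping spectra are denoted $\map(-,-)$, and $\sm$ is the $K(n)$-local smash product. Throughout, $G$ is a closed subgroup of $\bG$.

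\section{Permutation resolutions}\label{sec:algebra}

In this section we construct the algebraic resolutions.

\begin{rem}\label{rem:groups}
We use the following facts about a closed subgroup $H\subseteq\bG$.
\begin{enumerate}
\item The ring $\Zp\pr{H}$ is Noetherian \cite{Lazard}.
\item If $H$ is torsion-free and pro-$p$, then it is a Poincar\'e duality group of dimension $\dim H$ \cite{Lazard,Serre65}.
\item $H$ has finitely many conjugacy classes of finite $p$-subgroups. This is \cite[Theorem 4.23]{DDMS}, applied to a Sylow pro-$p$ subgroup.
\end{enumerate}
We fix an open normal torsion-free pro-$p$ subgroup $U\subseteq\bG$. For $F\in\cF$, the orbits of the centralizer $C_{\bG}(F)$ on $(\bG/H)^F$ inject into the set of $H$-conjugacy classes of homomorphisms $F\to H$. By (3), there are finitely many orbits.
\end{rem}

\subsection{Permutation modules for finite groups}
\begin{defn}
Let $\Gamma$ be a finite group. A \emph{$p$-permutation module} is a summand of $\Zp\pr{T}$ for a profinite $\Gamma$-set $T$. The \emph{Brauer quotient} of a $\Gamma$-module $N$ at a $p$-subgroup $Q$ is
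\[
N[Q]=N^Q\Big/\Big(pN^Q+\sum_{Q'\subsetneq Q}\tr_{Q'}^QN^{Q'}\Big).
\]
\end{defn}

The Brauer quotient is additive and commutes with cofiltered limits. From the case of finite sets we get $\Zp\pr{T}[Q]\cong\Fp\pr{T^Q}$. The next lemma is well known for finitely generated modules.

\begin{lem}\label{lem:split}
Let $f\colon A\to B$ be a map of $\Gamma$-modules, and let $Q$ range over the $p$-subgroups of $\Gamma$.
\begin{enumerate}
\item If every $f[Q]$ is surjective, then so is every $f^Q$.
\item If every $f^Q$ is surjective and $B$ is a $p$-permutation module, then $f$ has a section.
\item If every $f[Q]$ is injective, and $A$ and $B$ are summands of permutation modules on finite sets, then $f$ has a retraction.
\item A bounded below complex of $p$-permutation modules is contractible if all of its Brauer quotients are acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), induction on $|Q|$ shows that the transfers from proper subgroups lie in $f(A^Q)$. The cokernel of $f^Q$ is then a $p$-divisible pro-$p$ group, and hence is zero.

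For (2), by averaging we may assume that $\Gamma$ is a $p$-group. Let $W=\bigoplus_Q\Zp[\Gamma/Q]$ and $Y=\End_\Gamma(W)$. Consider the functor
\[
N\mapsto\widehat N=\Hom_\Gamma(W,N)=\bigoplus_QN^Q
\]
to profinite $Y$-modules. It preserves limits, and takes permutation modules on finite sets to projective modules. A cofiltered limit of projective profinite modules is projective. Indeed, it suffices to lift along surjections of finite modules \cite[Lemma 5.4.1]{RZ}, and a map to a finite module factors through a term of the system. Thus $\widehat B$ is projective, and the surjection $\widehat f$ has a section. The component of this section at $Q=1$ is a section of $f$.

For (3), let $A^*=\Hom(A,\Zp)$. The pairing $A^Q\times(A^*)^Q\to\Fp$ kills transfers in each variable, and induces a natural pairing of $A[Q]$ with $A^*[Q]$. This is perfect for permutation modules on finite sets, and so for their summands. Hence each $f^*[Q]$ is surjective, and $f^*$ has a section by (1) and (2).

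For (4), the lowest differential has a section by (1) and (2). We split off the resulting contractible summand and repeat.
\end{proof}

\subsection{$\cF$-resolutions}
\begin{defn}
A $\Lambda$-module is \emph{$\cF$-free} if it is a finite sum of modules $\Zp\pr{\bG/F}$ with $F\in\cF$, and \emph{$\cF$-projective} if it is a summand of an $\cF$-free module. An \emph{$\cF$-resolution} of $K_0=\Zp\pr{\bG/G}$ is a complex
\[
\cdots\to P_1\to P_0\to K_0\to0
\]
with each $P_s$ $\cF$-projective, which is exact on $F$-fixed points for every $F\in\cF$. For $s\geq1$ we write $K_s$ for the image of $P_s\to P_{s-1}$.
\end{defn}

\begin{rem}\label{rem:split}
If $F$ is any finite subgroup, then $\Zp\pr{\bG/F}$ is $\cF$-projective, by transfer from a Sylow subgroup. By Lemma~\ref{lem:split}(2) and induction on $s$, the sequences
\[
0\to K_{s+1}\to P_s\to K_s\to0
\]
of an $\cF$-resolution split over every $F\in\cF$. Conversely, splitting implies exactness on fixed points. So these are resolutions relative to the finite subgroups, as considered in \cite{Henn}.
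\end{rem}

\begin{prop}\label{prop:finite_type}
The module $\Zp\pr{\bG/G}$ has an $\cF$-resolution, possibly of infinite length, whose terms are finite sums of modules $\Zp\pr{\bG/F}$ for finite $p$-subgroups $F\subseteq G$.
\end{prop}

\begin{proof}
Suppose we have constructed $K_s$ so that the following hold for all $F\in\cF$.
\begin{enumerate}
\item[(a)] $K_s$ restricts to a $p$-permutation module over $F$.
\item[(b)] $K_s[F]$ is finitely generated over $\Fp\pr{C_\bG(F)}$, and vanishes unless $F$ is conjugate to a subgroup of $G$.
\end{enumerate}
These hold for $s=0$ by Remark~\ref{rem:groups}. For each of the finitely many conjugacy classes of finite $p$-subgroups $F\subseteq G$, choose finitely many elements of $K_s^F$ which generate $K_s[F]$. Together they define a map $P_s\to K_s$, with $P_s$ of the required form, which is surjective on all Brauer quotients. By Lemma~\ref{lem:split} it is surjective on fixed points and splits over each $F\in\cF$. Its kernel $K_{s+1}$ therefore satisfies (a), and $K_{s+1}[F]$ is a submodule of $P_s[F]$. Remark~\ref{rem:groups} shows that $P_s$ satisfies (b). Since $\Fp\pr{C_\bG(F)}$ is Noetherian, so does $K_{s+1}$.
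\end{proof}

\subsection{Bounding the length}
We will compare $\cF$-resolutions with a larger class of complexes, whose terms need not be finitely generated.

\begin{defn}
A complex $N$ of $\Lambda$-modules in degrees $\ge0$, with a map $N\to\Zp\pr{\bG/G}$, is \emph{admissible} if the map is a homotopy equivalence over every $F\in\cF$, and each $N_s$ is a summand of $\Zp\pr{T}$ for a profinite $\bG$-set $T$ on which $U$ acts freely.
\end{defn}

Every $\cF$-resolution is admissible, by Remark~\ref{rem:split}.

\begin{lem}\label{lem:serre}
There is an admissible complex which vanishes above degree $m=n^2[\bG:U]$.
\end{lem}

\begin{proof}
It suffices to treat $G=\bG$, since we can then form the completed tensor product with $\Zp\pr{\bG/G}$. For a $U$-module $B$, consider the tensor induction
\[
\Ten(B)=\widehat{\bigotimes}_{x\in\bG/U}\Zp\pr{x}\cotimes_{\Zp\pr{U}}B.
\]
This is a functor from $U$-modules to $\bG$-modules, with $\Ten(\Zp)=\Zp$. If $B$ is finitely generated and free, then $\Ten(B)=\Zp\pr{T}$ with $U$ acting freely on $T$. Each $F\in\cF$ acts freely on $\bG/U$, so we may choose an $F$-stable set of coset representatives. This identifies $\Ten(B)$ with a tensor power of $B$ on which $F$ permutes the factors. In particular, the restriction of $\Ten(B)$ to $F$ is a functor of the underlying $\Zp$-module of $B$.

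Choose a resolution $L\to\Zp$ of length $n^2$ by finitely generated free $\Zp\pr{U}$-modules, and let $A_\bullet$ be the corresponding simplicial module. Let $N$ be the normalized chain complex of $\Ten(A_\bullet)$, so that $N_q$ is a summand of $\Ten(A_q)$. The map $A_\bullet\to\Zp$ is a simplicial homotopy equivalence of profinite $\Zp$-modules, and any functor preserves simplicial homotopies. Hence $N\to\Zp$ is a homotopy equivalence over each $F\in\cF$.

Finally, $A_q$ is a sum of copies of the $L_k$ indexed by the surjections $[q]\to[k]$ with $k\le n^2$. Such a surjection separates $j$ from $j+1$ for at most $n^2$ values of $j$. If $q>m$, then for any $[\bG:U]$ of these surjections there is a $j$ such that all of them identify $j$ with $j+1$. Thus $\Ten(A_q)$ is spanned by degenerate elements, and $N_q=0$.
\end{proof}

\begin{lem}\label{lem:coinvariants}
Let $V\subseteq U$ be an open normal subgroup of $\bG$, and let $N$ be admissible.
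\begin{enumerate}
\item For each $p$-subgroup $Q\subseteq\bG/V$, the homology of $N_V[Q]$ vanishes in degrees greater than $\dim G$.
\item A map $N\to N'$ of admissible complexes over $\Zp\pr{\bG/G}$ induces a homotopy equivalence $N_V\to N'_V$ of complexes of $\bG/V$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ run over representatives for the $V$-conjugacy classes of subgroups of $\bG$ that map isomorphically onto $Q$. There are finitely many. For any $\Lambda$-module $B$, the maps $B^F\to(B_V)^Q$ induce a natural map
\begin{equation}\label{eq:brauer}
\bigoplus_FB[F]_{C_V(F)}\longrightarrow B_V[Q].
\end{equation}
Suppose that $V$ acts freely on $T$, and that the orbit $Vt$ is fixed by $Q$. Then the stabilizer of $t$ in the preimage of $Q$ maps isomorphically onto $Q$, and moving $t$ within its orbit conjugates this stabilizer by $V$. Moreover, $N_V(F)=C_V(F)$, because $F\cap V=1$. It follows that
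\[
(V\backslash T)^Q=\coprod_FC_V(F)\backslash T^F.
\]
Hence \eqref{eq:brauer} is an isomorphism for $B=\Zp\pr{T}$, and so for the terms of $N$.

The complex $N[F]$ is a resolution of $\Fp\pr{(\bG/G)^F}$. Its terms are projective over $\Fp\pr{C_V(F)}$, since $C_V(F)$ acts freely on each $T^F$. We obtain an isomorphism
\[
H_*(N_V[Q])\cong\bigoplus_FH_*\big(C_V(F);\Fp\pr{(\bG/G)^F}\big),
\]
natural in $N$. By Remark~\ref{rem:groups} and Shapiro's lemma, the right side is a finite sum of groups $H_*(C_V(F)\cap gGg^{-1};\Fp)$. The groups $C_V(F)\cap gGg^{-1}$ are torsion-free of dimension at most $\dim G$, which gives (1). By naturality, the cone of $N_V\to N'_V$ has acyclic Brauer quotients, so (2) follows from Lemma~\ref{lem:split}(4).
\end{proof}

\begin{thm}\label{thm:algebra}
The module $\Zp\pr{\bG/G}$ has an $\cF$-resolution of length $\dim G$, whose terms are summands of finite sums of modules $\Zp\pr{\bG/F}$ for finite $p$-subgroups $F\subseteq G$.
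\end{thm}

\begin{proof}
We first note that a map $A\to B$ of finitely generated $\Lambda$-modules has a section as soon as every $A_V\to B_V$ does, for $V$ as in Lemma~\ref{lem:coinvariants}. Indeed, the sets of sections at the levels $V$ form an inverse system of non-empty compact spaces, and a point of the limit is a section of $A\to B$. The same holds for retractions.

Let $P$ be the resolution of Proposition~\ref{prop:finite_type}, and $N$ the complex of Lemma~\ref{lem:serre}. The augmented complex of $N$ is exact on $F$-fixed points for $F\in\cF$, so there is a chain map $P\to N$ over $\Zp\pr{\bG/G}$. By Lemma~\ref{lem:coinvariants}(2), $P_V$ is homotopy equivalent to a complex that vanishes above degree $m$. There are therefore maps $h$ with $\partial h+h\partial=1$ on $(P_{m+1})_V$. Then $\partial h$ is an idempotent on $(P_m)_V$ with the same image as $\partial$, and so $(P_m)_V\to(K_m)_V$ has a section. It follows that $K_m$ is a summand of $P_m$. Truncating, we obtain an $\cF$-resolution of length $m$.

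Now suppose that $P$ is an $\cF$-resolution of length $\ell>\dim G$. By Lemma~\ref{lem:coinvariants}(1), the map $(P_\ell)_V\to(P_{\ell-1})_V$ is injective on all Brauer quotients. It has a retraction by Lemma~\ref{lem:split}(3), and hence so does $P_\ell\to P_{\ell-1}$. Thus $K_{\ell-1}$ is a summand of $P_{\ell-1}$, and we can shorten the resolution by one.
\end{proof}

For $G=\bG$ we can dispense with summands. The reason is familiar from Wall's finiteness obstruction, which vanishes for a mapping torus.

\begin{cor}\label{cor:free}
The trivial module $\Zp$ has an $\cF$-resolution of length $n^2$ with $\cF$-free terms.
\end{cor}

\begin{proof}
Write $d=n^2$. The reduced norm gives a surjection $\bG\to\Zp^\times/\mathrm{torsion}\cong\Zp$. Its kernel $\bG^1$ has dimension $d-1$ and contains every finite subgroup. If $\gamma$ is a topological generator of the quotient, then
\[
0\to\Zp\pr{\bG/\bG^1}\xrightarrow{\gamma-1}\Zp\pr{\bG/\bG^1}\to\Zp\to0
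\]
is exact, and the finite subgroups act trivially on it. Take an $\cF$-resolution of $\Zp\pr{\bG/\bG^1}$ of length $d-1$, and lift $\gamma-1$ to a self-map of it. The cone $P$ is an $\cF$-resolution of $\Zp$ of length $d$. It satisfies $\sum_s(-1)^s[P_s]=0$ in the Grothendieck group of $\cF$-projective modules under direct sum.

We may add to $P$ a complex $B\xrightarrow{=}B$, with $B$ $\cF$-projective, without changing these properties. Doing so in degrees $(s+1,s)$ for $s=0,\ldots,d-1$ in turn, we make $P_0,\ldots,P_{d-1}$ $\cF$-free. Then $[P_d]$ is a difference of classes of $\cF$-free modules, so $P_d\oplus B$ is $\cF$-free for some $\cF$-free $B$. We add $B\xrightarrow{=}B$ in degrees $(d,d-1)$.
\end{proof}

\section{Profinite $\bG$-spectra}\label{sec:spectra}

In this section we introduce a stable $\infty$-category in which $\cF$-resolutions can be lifted to the sphere. We use standard facts about genuine equivariant spectra for finite groups \cite{LMS}. For their functoriality in the group, see \cite[\S9]{BH}.

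\subsection{The category}
For a finite group $\Gamma$, let $\Sp_\Gamma^\omega$ denote the $\infty$-category of compact genuine $\Gamma$-spectra. We set
\[
\Sp_\bG^\omega=\colim_V\Sp_{\bG/V}^\omega,
\]
where $V$ runs over the open normal subgroups and the transition functors are inflations. It is generated, as a thick subcategory, by the suspension spectra of finite $\bG$-sets. For each finite subgroup $F\subseteq\bG$ there is a restriction functor $\res_F\colon\Sp_\bG^\omega\to\Sp_F^\omega$.

\begin{defn}
Let $\cT\subseteq\Sp_\bG^\omega$ be the full subcategory of objects killed by a power of $p$, and let $\cC=\Pro(\cT)$. For a pro-object $X=\{X_\alpha\}$ and a finite subgroup $F$, define
\[
R_FX=\lim_\alpha\res_FX_\alpha\in\Sp_F,\qquad M(X)=\pi_0R_1X.
\]
For a closed subgroup $H$, define $S^0\pr{\bG/H}\in\cC$ to be the pro-object
\[
\{\Sigma^\infty_+(\bG/VH)\wedge S^0/p^j\}_{V,j}.
\]
Let $\cC_0\subseteq\cC$ be the thick subcategory generated by these objects.
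\end{defn}

\begin{rem}
The $\infty$-category $\cC$ is stable and has all limits. The functors $R_F$ are exact, and are compatible with restriction to subgroups. The equivariant homotopy groups of each $\res_FX_\alpha$ are finite $p$-groups, and so $\pi_k^FR_FX=\lim_\alpha\pi_k^F\res_FX_\alpha$ is a pro-$p$ group. In particular, $M$ is a functor to $\Lambda$-modules, with $M(S^0\pr{\bG/H})=\Zp\pr{\bG/H}$. The $F$-spectrum $R_FS^0\pr{\bG/H}$ is connective, and hence $R_FX$ is bounded below for all $X\in\cC_0$.
\end{rem}

The identity coset defines a map of $F$-spectra $\iota\colon S^0\to R_FS^0\pr{\bG/F}$.

\begin{lem}\label{lem:represent}
Let $F\subseteq\bG$ be finite and $X\in\cC$. Applying $R_F$ and composing with $\iota$ gives an equivalence
\[
\map_\cC(S^0\pr{\bG/F},X)\simeq(R_FX)^F.
\]
\end{lem}

\begin{proof}
Both sides preserve cofiltered limits in $X$, so we may assume $X\in\cT$. Since $X$ is killed by a power of $p$, the Moore spectra can be omitted, and the left side is
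\[
\colim_V\map_{\Sp_\bG^\omega}(\Sigma^\infty_+\bG/VF,X)\simeq\colim_{W\subseteq V}\map_{\Sp_{\bG/W}}(\Sigma^\infty_+\bG/VF,X).
\]
The pairs with $W=V$ are cofinal. Suppose that $V$ is small enough that $X$ is defined over $\bG/V$ and $V\cap F=1$. Then $\bG/VF=(\bG/V)/F$, and the map from the term indexed by $(V,V)$ to $(\res_FX)^F$ is the equivalence given by the induction-restriction adjunction.
\end{proof}

\subsection{Base change to $\HZ$}
Let $\HZ$ denote the Eilenberg--Mac\,Lane spectrum of the constant Mackey functor. For $p$-groups, smashing with it detects connectivity.

\begin{lem}\label{lem:hurewicz}
Let $F$ be a finite $p$-group, and $Y$ a bounded below $F$-spectrum whose equivariant homotopy groups are pro-$p$ groups. If $\HZ\wedge Y$ is connective, then $Y$ is connective and $\pi_0^FY\to\pi_0^F(\HZ\wedge Y)$ is surjective.
\end{lem}

\begin{proof}
Suppose $Y\ne0$. Let $k$ be the least degree in which $Y$ has a non-zero homotopy group, and let $H$ be minimal with $\pi_k^HY\ne0$. Both $Y$ and $\HZ\wedge Y$ are $k$-connective, and are $(k+1)$-connective over the proper subgroups of $H$. By the isotropy separation sequence, $\pi_k^H$ of each agrees with $\pi_k$ of its geometric fixed points. Therefore
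\[
\pi_k^H(\HZ\wedge Y)\cong\pi_0(\Phi^H\HZ)\otimes\pi_k^HY.
\]
The group $\pi_0\Phi^H\HZ$ is $\mathbb{Z}$ modulo the indices of the proper subgroups of $H$, so it is $\mathbb{Z}$ or $\mathbb{Z}/p$. A non-zero pro-$p$ group is not $p$-divisible. Hence $\pi_k^H(\HZ\wedge Y)\ne0$, and $k\ge0$.

The fiber $J$ of $S^0\to\HZ$ is connective, because each Burnside ring surjects onto $\mathbb{Z}$. Thus $\pi_{-1}^F(J\wedge Y)=0$, which gives the surjectivity.
\end{proof}

\begin{defn}
For $X\in\cC_0$ and $F\in\cF$, write $h_k^F(X)=\pi_k^F(\HZ\wedge R_FX)$. We call $X$ \emph{pure} if, for every $F\in\cF$, we have $h_k^F(X)=0$ for $k\ne0$ and restriction induces an isomorphism $h_0^F(X)\cong h_0^1(X)^F$.
\end{defn}

If $X$ is pure, then each $R_FX$ is connective by Lemma~\ref{lem:hurewicz}. The Hurewicz theorem gives $M(X)\cong h_0^1(X)$, and so $h_0^F(X)\cong M(X)^F$ naturally. Finite sums and retracts of pure objects are pure.

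\begin{prop}\label{prop:pure}
\leavevmode
\begin{enumerate}
\item The object $S^0\pr{\bG/H}$ is pure for every closed subgroup $H$.
\item Let $f\colon X\to X'$ be a map of pure objects such that $M(X)^F\to M(X')^F$ is surjective for all $F\in\cF$. Then the fiber of $f$ is pure, and $M(\operatorname{fib}f)=\ker M(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
For a finite $F$-set $T$, the spectrum $\HZ\wedge\Sigma^\infty_+T\wedge S^0/p^j$ has homotopy concentrated in degree $0$. Its value at $F$ is $(\mathbb{Z}/p^j[T])^F$, and restriction to the trivial group is the inclusion. The $F$-spectrum $\HZ$ has a cell structure with finitely many cells in each dimension, so smashing with it commutes with limits of towers of connective $F$-spectra. Passing to the limit gives (1). Part (2) follows from the long exact sequences for the functors $h_*^F$.
\end{proof}

\subsection{Lifting maps and summands}
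\begin{prop}\label{prop:lift}
Let $Q=\bigoplus_iS^0\pr{\bG/F_i}$ be a finite sum, with each $F_i$ finite.
\begin{enumerate}
\item If $X$ is pure and $P$ is a retract of $Q$, then $[P,X]\to\Hom_\Lambda(M(P),M(X))$ is surjective.
\item Every summand of $M(Q)$ is of the form $M(P)$ for a retract $P$ of $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) it is enough to take $P=S^0\pr{\bG/F}$. By Lemma~\ref{lem:represent}, the map in question is then the restriction map $\pi_0^FR_FX\to M(X)^F$. If $F\in\cF$, this is surjective by Lemma~\ref{lem:hurewicz}. In general, let $F'$ be a Sylow $p$-subgroup of $F$. Given $x\in M(X)^F$, we lift $[F:F']^{-1}x$ to $\pi_0^{F'}R_FX$ and apply the transfer.

For (2), let $e$ be an idempotent endomorphism of $M(Q)$. By (1) there is a map $x\colon Q\to Q$ with $M(x)=e$. Write $Q$ as the limit of a tower $\{Q_j\}$ in $\cT$, with projections $q_j$. By Lemma~\ref{lem:represent} the spectra $\map(Q,Q_j)$ have finite homotopy groups, so that $[Q,Q]=\lim_j[Q,Q_j]$. On the finite set $[Q,Q_j]$, precomposition with $x^{k!}$ is idempotent and independent of $k$ once $k$ is large. We can therefore define $\epsilon\in[Q,Q]$ by requiring $q_j\epsilon=q_jx^{k!}$ for $k\gg0$.

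Any map $y\colon Q\to Q_j$ factors through some $q_i$, and so $y\epsilon=yx^{k!}$ for $k\gg0$. Taking $y=q_j\epsilon$ shows that $\epsilon^2=\epsilon$. Since $M(Q)=\lim_jM(Q_j)$, we also have $M(\epsilon)=e$. Finally, $\epsilon$ splits, because $\cC$ is stable and has countable products \cite[Proposition 3.2]{BN}.
\end{proof}

\section{Descent and realization}\label{sec:descent}

In this section we pass from $\cC$ to $K(n)$-local spectra, and prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{From profinite $\bG$-spectra to $K(n)$-local spectra}
We need two results from the literature. The first collects the main theorems of \cite{DH}.

\begin{thm}[Devinatz--Hopkins]\label{thm:dh}
There is a contravariant functor $\bG/V\mapsto E^{hV}$ from finite continuous $\bG$-sets to $K(n)$-local commutative ring spectra, which takes disjoint unions to products. For $H$ closed, put $E^{hH}=L_{K(n)}\colim_VE^{hVH}$, with $V$ running over the open normal subgroups. Then the following hold.
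\begin{enumerate}
\item We have $E^{h\bG}\simeq L_{K(n)}S^0$ and $E^{h\{1\}}\simeq E$. For finite $F$, the spectrum $E^{hF}$ is the usual homotopy fixed point spectrum.
\item If $V'$ is an open normal subgroup of an open subgroup $V$, then $E^{hV}\simeq(E^{hV'})^{hV/V'}$.
\item There is an isomorphism of Morava modules $E^\vee_*E^{hH}\cong\Map^c(\bG/H,E_*)$, where $\bG$ acts on the right side by conjugation. Evaluation at $gH$ is induced by the $E$-linear extension of $E^{hH}\to E\xrightarrow{g}E$.
\end{enumerate}
\end{thm}

The second is a form of the Hopkins--Ravenel smash product theorem; see \cite{Mathew} and \cite[\S4]{Heard}.

\begin{thm}[Hopkins--Ravenel]\label{thm:hr}
The algebra $E$ is descendable in $K(n)$-local spectra. In particular, a $K(n)$-local spectrum $Z$ with $E^\vee_*Z=0$ is zero.
\end{thm}

Let $\cX$ be the $\infty$-category of sheaves of spectra on the site of finite continuous $\bG$-sets. By Theorem~\ref{thm:dh}(2), the spectra $E^{hV}$ form an object $\mathbf{E}\in\cX$. For $V$ open and normal there are functors
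\[
\Sp_{\bG/V}^\omega\to\Fun(B(\bG/V),\Sp)\to\cX,
\]
given by taking the underlying spectrum with its action and then pulling back. They are compatible with inflation, and so define an exact functor $b\colon\Sp_\bG^\omega\to\cX$. It takes $\Sigma^\infty_+T$ to the suspension spectrum of the sheaf represented by $T$.

\begin{defn}
Let $\Psi$ be the exact functor from $\cC^{\mathrm{op}}$ to $K(n)$-local spectra given by
\[
\Psi(\{X_\alpha\})=L_{K(n)}\colim_\alpha\map_\cX(bX_\alpha,\mathbf{E}).
\]
\end{defn}

\begin{prop}\label{prop:psi}
We have $\Psi(S^0\pr{\bG/H})\simeq E^{hH}$. For $X\in\cC$ there is a natural map
\[
\rho_X\colon E^\vee_*\Psi(X)\to\Hom^c(M(X),E_*).
\]
It is an isomorphism of Morava modules if $X$ is a retract of a finite sum of objects $S^0\pr{\bG/H}$.
\end{prop}

\begin{proof}
By construction, $\Psi(S^0\pr{\bG/H})$ is the $K(n)$-localization of $\colim_{V,j}E^{hVH}\wedge D(S^0/p^j)$. The map $\colim_jD(S^0/p^j)\to S^0$ is a $K(n)$-equivalence, which gives the first claim.

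The stalk functor $\cX\to\Sp$ takes $bX_\alpha$ to the underlying spectrum $\res_1X_\alpha$. It takes $\mathbf{E}$ to $\colim_VE^{hV}$, which maps to $E$. We obtain natural $E$-linear maps
\[
E\sm\Psi(X)\to L_{K(n)}\colim_\alpha\map(\res_1X_\alpha,E)\to\map(R_1X,E).
\]
Thus a class $y\in E^\vee_*\Psi(X)$ defines a homomorphism $\rho_X(y)$ from $M(X)=\pi_0R_1X$ to $E_*$.

To see that it is continuous, recall that there is a cofinal family of open ideals $\mathfrak{a}\subseteq E_0$ for which $E_*/\mathfrak{a}$ is the $E$-homology of a finite type $n$ spectrum \cite[\S4]{HS}. After smashing with this spectrum, the colimit in the middle term is already $K(n)$-local, and the image of $y$ comes from some stage $\alpha$. So the reduction of $\rho_X(y)$ modulo $\mathfrak{a}$ factors through the finite group $\pi_0\res_1X_\alpha$.

For $X=S^0\pr{\bG/H}$, the value of $\rho_X(y)$ on the coset $gH$ is the evaluation described in Theorem~\ref{thm:dh}(3). Hence $\rho_X$ is the isomorphism
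\[
E^\vee_*E^{hH}\cong\Map^c(\bG/H,E_*)\cong\Hom^c(\Zp\pr{\bG/H},E_*).
\]
The general case follows by naturality.
\end{proof}

\subsection{Realizing resolutions}
\begin{thm}\label{thm:realization}
Let $P_\bullet\to\Zp\pr{\bG/G}$ be an $\cF$-resolution of length $d$. Write each $P_s$ as a summand of a finite sum $\bigoplus_i\Zp\pr{\bG/F_{s,i}}$, with $F_{s,i}$ finite. Then there is a resolution
\[
E^{hG}\to Y_0\to\cdots\to Y_d
\]
with the following properties.
\begin{enumerate}
\item $Y_s$ is a retract of $\bigvee_iE^{hF_{s,i}}$, and is the whole wedge if $P_s$ is the whole sum.
\item The augmented complex of Morava modules is is obtained, up to isomorphism, by applying $\Hom^c(-,E_*)$ to $P_\bullet\to\Zp\pr{\bG/G}$.
\item The spectra $Z_s$ of Definition~\ref{def:resolution} satisfy $E^\vee_*Z_s\cong\Hom^c(K_s,E_*)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:lift}(2), there is a retract $\widetilde P_s$ of $\bigoplus_iS^0\pr{\bG/F_{s,i}}$ with $M(\widetilde P_s)=P_s$. If $P_s$ is the whole sum, we take $\widetilde P_s$ to be the whole sum as well. We construct pure objects $X_s$ with $M(X_s)=K_s$, beginning with $X_0=S^0\pr{\bG/G}$. Given $X_s$, Proposition~\ref{prop:lift}(1) lifts the map $P_s\to K_s$ to $\cC$, and we form the fiber sequence
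\[
X_{s+1}\to\widetilde P_s\to X_s.
\]
The map $P_s\to K_s$ is surjective on $F$-fixed points for all $F\in\cF$. By Proposition~\ref{prop:pure}(2), $X_{s+1}$ is pure and $M(X_{s+1})=K_{s+1}$.

Now put $Z_s=\Psi(X_s)$ and $Y_s=\Psi(\widetilde P_s)$. We have cofiber sequences $Z_s\to Y_s\to Z_{s+1}$, and Proposition~\ref{prop:psi} gives $Z_0\simeq E^{hG}$ and (1). Consider the commutative diagram
\[
\begin{array}{ccccc}
E^\vee_*Z_s&\longrightarrow&E^\vee_*Y_s&\longrightarrow&E^\vee_*Z_{s+1}\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\Hom^c(K_s,E_*)&\longrightarrow&\Hom^c(P_s,E_*)&\longrightarrow&\Hom^c(K_{s+1},E_*)
\end{array}
\]
whose vertical maps are given by $\rho$. The bottom row is short exact, because $P_s\to K_s$ splits over $\Zp$. The middle map is an isomorphism. If the left map is an isomorphism, then $E^\vee_*Z_s\to E^\vee_*Y_s$ is injective. In that case the top row is short exact, and the right map is an isomorphism too. The left map is an isomorphism for $s=0$, so induction gives (2) and (3). Finally, $K_{d+1}=0$, so $E^\vee_*Z_{d+1}=0$. By Theorem~\ref{thm:hr} we have $Z_{d+1}=0$.
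\end{proof}

\begin{cor}\label{cor:main}
Theorem~\ref{thm:A} holds.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:realization} to the resolutions of Corollary~\ref{cor:free} and Theorem~\ref{thm:algebra}.
\end{proof}

\begin{rem}
Smashing the resolution of the sphere with any spectrum $X$ gives a spectral sequence
\[
E_1^{s,t}=\pi_t(Y_s\sm X)\Longrightarrow\pi_{t-s}L_{K(n)}X,
\]
concentrated in the range $0\le s\le n^2$. Its $E_1$-term is made up of finite sums of the groups $\pi_t(E^{hF}\sm X)$.
\end{rem}

\begin{ex}
If $\bG$ has no $p$-torsion, then $\cF$ consists of the trivial group, and every $Y_s$ is a finite wedge of copies of $E$. If $n=1$ and $p=2$, then $\bG^1=\{\pm1\}$, and the two-term complex in the proof of Corollary~\ref{cor:free} is already $\cF$-free. Its realization has the form $L_{K(1)}S^0\to KO_2\to KO_2$.
\end{ex}

\section{The index of descendability}\label{sec:index}

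In this section we prove Theorem~\ref{thm:C}.

\begin{nota}
Let $R=\prod E^{hF}$, where $F$ runs over the finitely many conjugacy classes in $\cF$. Let $\xi\colon I\to L_{K(n)}S^0$ be the fiber of the unit of $R$. For a $K(n)$-local ring spectrum $A$, we say that $X$ has \emph{$A$-level at most $m$} if it is a retract of a spectrum with an $m$-step filtration whose layers are retracts of $K(n)$-local $A$-modules.
\end{nota}

\begin{rem}\label{rem:level}
The map $\xi^{\sm m}$ is null if and only if $L_{K(n)}S^0$ has $R$-level at most $m$; compare \cite[\S3]{Mathew}. Indeed, $\xi\sm X$ is null when $X$ is a retract of an $R$-module, and so $\xi^{\sm m}\sm X$ is null when $X$ has level at most $m$, by induction on $m$. Conversely, if $\xi^{\sm m}$ is null, then the sphere is a retract of its cofiber. This cofiber is filtered by the $R$-modules $R\sm I^{\sm j}$ for $0\le j<m$. The same applies with $E$ in place of $R$.
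\end{rem}

The lower bound comes from the torsion-free subgroup $U$.

\begin{prop}\label{prop:lower}
The spectrum $E^{hU}$ does not have $E$-level at most $n^2$.
\end{prop}

\begin{proof}
Write $d=n^2$. Choose a resolution of $\Zp$ of length $d$ by finitely generated free $\Zp\pr{U}$-modules, and induce it to a free resolution $P_\bullet\to\Zp[\bG/U]$. Each $F\in\cF$ acts freely on $\bG/U$, so this splits over $F$ and is an $\cF$-resolution. Realize it by Theorem~\ref{thm:realization}, with each $Y_s$ a finite wedge of copies of $E$. Let $\partial_s\colon\Sigma^{-1}Z_{s+1}\to Z_s$ be the connecting maps, and let $\partial\colon\Sigma^{-d}Z_d\to Z_0=E^{hU}$ be their composite.

We first show that $\partial\neq0$. Since $E^\vee_*E$ is pro-free and $Y_s$ is a finite wedge of copies of $E$, the group $[E,Y_s]_*$ is the group of maps of Morava modules from $E^\vee_*E$ to $E^\vee_*Y_s$; see \cite[\S2]{GHMR}. This identifies the complex $[E,Y_\bullet]_t$ with $\Hom_\Lambda(P_\bullet,E_t\pr{\bG})$, where
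\[
E_t\pr{\bG}=E_t\cotimes\Lambda
\]
carries the diagonal action. The cohomology of this complex is $H^*(U;E_t\pr{\bG})$. Untwisting the action shows that $E_t\pr{\bG}$ is a product of copies of $\Zp\pr{U}$, and it is non-zero for $t$ even. By Poincar\'e duality, the cohomology is concentrated in degree $d$, and is non-zero for $t$ even. The spectral sequence obtained by mapping $E$ into the finite tower is therefore concentrated on the line $s=d$ at its $E_2$-page, and is non-zero. Hence $\partial$ is non-zero on $[E,-]_*$.

On the other hand, $\partial_s$ is zero on Morava modules. The module $E^\vee_*Z_{s+1}\cong\Hom^c(K_{s+1},E_*)$ is pro-free, being a summand of $E^\vee_*Y_s$, and so $E\sm\partial_s$ is null. It follows that any map from $Z_s$ to a $K(n)$-local $E$-module vanishes on composition with $\partial_s$. By induction over the filtration, any map from $Z_0$ to a spectrum of $E$-level at most $d$ vanishes on composition with $\partial$. The identity of $E^{hU}$ does not, which proves the claim.
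\end{proof}

\begin{thm}\label{thm:index}
The map $\xi^{\sm m}$ is null if and only if $m\ge n^2+1$. Any resolution of $L_{K(n)}S^0$ by retracts of wedges of suspensions of spectra $E^{hF}$, with $F$ finite, has length at least $n^2$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:A} the sphere has $R$-level at most $n^2+1$, so $\xi^{\sm(n^2+1)}$ is null.

For $F\in\cF$, the $\bG$-set $\bG/U\times\bG/F$ is a finite union of free orbits. Choosing a point in each orbit gives a map of commutative ring spectra from $E^{hU}\sm E^{hF}$ to a finite product of copies of $E$. It is an isomorphism on Morava modules by Theorem~\ref{thm:dh}(3), and hence is an equivalence. Thus $E^{hU}\sm R$ is an $E$-algebra. If the sphere had $R$-level at most $n^2$, then smashing with $E^{hU}$ would show that $E^{hU}$ has $E$-level at most $n^2$. This contradicts Proposition~\ref{prop:lower}, so $\xi^{\sm n^2}$ is not null.

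For the last claim, note that $E^{hF}$ is a retract of $E^{hF'}$ when $F'$ is a Sylow $p$-subgroup of $F$. A resolution of length $\ell$ therefore shows that the sphere has $R$-level at most $\ell+1$.
\end{proof}

We finish with quantitative forms of the two consequences of descendability mentioned in the introduction.

\begin{cor}
\leavevmode
\begin{enumerate}
\item Let $f_0,\ldots,f_{n^2}$ be maps of $K(n)$-local spectra, each of which becomes null after smashing with $E^{hF}$ for every $F\in\cF$. Then $f_0\sm\cdots\sm f_{n^2}$ is null. In particular, the kernel of $\pi_*L_{K(n)}S^0\to\pi_*R$ is an ideal whose $(n^2+1)$-st power is zero.
\item Suppose that $E^{hF}$ has $E$-level at most $e$ for every $F\in\cF$. Then, for every spectrum $X$, the $E_\infty$-page of the $K(n)$-local $E$-Adams spectral sequence vanishes in filtrations $s\ge e(n^2+1)$.
\end{enumerate}
\end{cor}

\begin{proof}
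In (1), the composite of $f_i\colon A_i\to B_i$ with $B_i\to R\sm B_i$ is null, so $f_i$ factors through $\xi\sm B_i$. The smash product of the $f_i$ then factors through a smash product with $\xi^{\sm(n^2+1)}$, which is null.

In (2), let $\xi_E$ be the fiber of the unit of $E$. The map $\xi_E^{\sm e}\sm Y_s$ is null for each term $Y_s$ of the resolution in Theorem~\ref{thm:A}. Induction over the tower shows that $\xi_E^{\sm e(n^2+1)}$ is null. Hence every composite of $e(n^2+1)$ successive maps in the Adams tower of $X$ is null.
\end{proof}

\end{document}
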